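\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,geometry,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\bga}{\boldsymbol\gamma}
\newcommand{\bbe}{\boldsymbol\beta}

\begin{document}

\title[Poisson statistics in the length spectrum]{Poisson statistics and Cram\'er's law in the length spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the distribution of the gaps in the length spectrum for almost every smooth metric of negative curvature on a closed manifold, in any dimension. At the scale of the mean spacing, which is exponentially small, all correlation functions are those of a Poisson process and the gaps are exponentially distributed. The largest gaps have the size predicted by Cram\'er's model of the primes, with the exact constant.
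\end{abstract}
\maketitle

\section{Introduction}

Let $(M,g)$ be a closed connected manifold of dimension at least two with negative sectional curvature, and let $\ell_1\le\ell_2\le\cdots$ be the lengths of its primitive unoriented closed geodesics. Margulis \cite{Mar69} proved that
\begin{equation}\label{margulis}
\sharp\{n:\ \ell_n\le x\}\sim\frac{e^{hx}}{2hx},\qquad x\to\infty,
\end{equation}
where $h$ is the topological entropy of the geodesic flow. The mean density of the lengths and the normalized gaps are therefore
\[
D(x)=\frac{e^{hx}}{2x},\qquad s_n=D(\ell_n)(\ell_{n+1}-\ell_n).
\]
How are the $s_n$ distributed? Numerical work on chaotic systems indicates that, at the scale of their mean spacing, the lengths of periodic orbits look like a Poisson process \cite{HS92,CPS98,SV03}. The same is expected of the prime numbers \cite{Gal76}, for which Cram\'er's model \cite{Cra36} also predicts that the largest of the first $n$ normalized gaps is asymptotic to $\log n$. Such laws cannot hold for every metric, since lengths have exponentially large multiplicities on arithmetic surfaces.

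Known results are of two kinds. The first counts lengths, or pairs of lengths, in shrinking intervals: see \cite{Dol98,PS98,PS06,PeSt12,PaPa22}. These intervals still contain exponentially many lengths, so individual gaps are not seen. The second concerns the lower bound
\begin{equation}\label{separation}
|\ell-\ell'|\ge Ce^{-\nu\max(\ell,\ell')}
\end{equation}
for distinct lengths. Dolgopyat and Jakobson \cite{DJ16} showed that it fails for Baire generic metrics, and asked about the gaps of almost every metric. Schenck \cite{Sch20} proved that \eqref{separation} holds on a $C^k$-dense set, and Drach and Kaloshin \cite{DK26} that it holds on a prevalent set of $C^k$ metrics. A Poisson law is known in a different regime, that of bounded lengths on random hyperbolic surfaces whose genus tends to infinity \cite{MP19}; see also \cite{Rud26}. As far as we know, no fixed negatively curved manifold was known to have even Poisson pair correlation.

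We show that both predictions are true for almost every smooth metric. To define the measure, fix a smooth Riemannian metric $\bar g$ on $M$. For each integer $q\ge3$, choose a maximal $e^{-q}$-separated set $\mathcal X_q\subset M$. For $x\in\mathcal X_q$, choose a smooth $b_{q,x}:M\to[0,1]$ equal to $1$ on $B(x,3e^{-q})$ and supported in $B(x,4e^{-q})$, with $\|b_{q,x}\|_{C^k}\le C_ke^{kq}$ for all $k$. Let $\omega=(\omega_{q,x})$ be independent random variables with a common $C^\infty$ density supported in $[-1,1]$. We call $q$ the \emph{level} of the coordinate $\omega_{q,x}$. Given a smooth symmetric $2$-tensor $g_0$, set
\[
g_\omega=g_0+f_\omega\bar g,\qquad f_\omega=\sum_{q\ge3}(\log q)^{-q}\sum_{x\in\mathcal X_q}\omega_{q,x}b_{q,x}.
\]
The series converges in $C^\infty(M)$, uniformly in $\omega$.

\begin{thm}\label{main}
For almost every $\omega$ such that $g_\omega$ is a metric of negative curvature, the lengths $\ell_n$ of $g_\omega$ are distinct and have the following properties.

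(i) For every $k\ge1$ and every $\phi\in C_c(\R^k)$,
\[
\lim_{n\to\infty}\frac1n\sum_{j\le n}\ \sum_{j_1,\dots,j_k}\phi\big(D(\ell_j)(\ell_{j_1}-\ell_j),\dots,D(\ell_j)(\ell_{j_k}-\ell_j)\big)=\int_{\R^k}\phi,
\]
where $j,j_1,\dots,j_k$ are distinct. Consequently, for $a_1,\dots,a_k\ge0$,
\[
\lim_{n\to\infty}\frac1n\sharp\{j\le n:\ s_{j+1}>a_1,\dots,s_{j+k}>a_k\}=e^{-(a_1+\dots+a_k)}.
\]

(ii) The largest gaps satisfy $\max_{j\le n}s_j\sim\log n$.

(iii) The smallest gaps satisfy $\min_{j\le n}s_j\le n^{-1+o(1)}$.
\end{thm}

The law of $f_\omega\bar g$ is compactly supported and $g_0$ is arbitrary. Hence these properties are prevalent in the sense of \cite{HSY92}, and in particular dense, among $C^\infty$ metrics of negative curvature. If $g_0$ is conformal to $\bar g$, the theorem is a statement about one conformal class.

In terms of the norms $p_n=e^{h\ell_n}$, which have half the density of the primes, (ii) gives the analogue of Cram\'er's conjecture:
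\[
\limsup_{n\to\infty}\frac{p_{n+1}-p_n}{(\log p_n)^2}=2.
\]
Part (iii) shows that, almost surely, \eqref{separation} fails for every $\nu<2h$. Our proof needs perturbations at all small scales. It says nothing about analytic metrics or about Teichm\"uller space.

\medskip

The starting point is Schenck's observation that a bump can change the length of one closed geodesic while leaving others untouched. Random series and the Borel--Cantelli lemma are used as in \cite{DK26}. The difficulty is that lengths are not independent: a geodesic may be assembled from pieces of others, and then no bump of the required size is available. Moreover, (ii) concerns events of probability about $e^{-hx}$, so more than $x$ geodesics must be controlled at once. Our main estimate, Proposition~\ref{products}, shows that all these dependent configurations together are negligible.

\section{Moving one length at a time}

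We first fix some notation. The set of $\omega$ for which $g_\omega$ is negatively curved is open. It is a countable union of small compact boxes, each defined by restricting finitely many coordinates to intervals. We condition on one such box $\Omega$ of positive measure. The coordinates remain independent, and those of high level keep their law. The metrics $g_\omega$, $\omega\in\Omega$, form a compact convex family in $C^\infty$, over which the constants $c,C>0$ are uniform unless stated otherwise. The conclusions of the theorem are scale invariant, so we may assume that all injectivity radii exceed $10$.

Closed geodesics are primitive and unoriented unless stated otherwise. We identify them with their free homotopy classes, so that the length $\ell_\gamma$ is a function of $\omega$. We write $\bga\subset T^1M$ for the set of unit vectors tangent to $\gamma$, in both directions. For some $\kappa\ge1$, the geodesic flow and the Sasaki distance satisfy
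\begin{equation}\label{growth}
d(\Phi^tv,\Phi^tw)\le e^{\kappa|t|}d(v,w).
\end{equation}

We use structural stability in the following form \cite{LMM86,KKPW89}. The geodesic flow of a metric $g$ near a given smooth negatively curved metric is orbit equivalent to the flow of the latter, with a H\"older time change. For each $j$ there is $k$ such that the equivalence and the time change, viewed as continuous maps, are locally $C^j$ functions of $g\in C^k$. Since $\ell_\gamma$ is the integral of the time change over a fixed orbit, compactness gives
\begin{equation}\label{derivatives}
|\partial^j\ell_\gamma/\partial\omega_{q,x}^j|\le C_j\ell_\gamma .
\end{equation}
Changing the coordinates of level $\ge q$ changes the metric by $O(e^{-2q})$ in any fixed $C^k$ norm. It therefore moves each closed geodesic by $O(e^{-2q})$, and multiplies lengths, distances and the entropy by $1+O(e^{-2q})$.

From now on $T$ is a large integer, and we study lengths close to $T$. Put $m=\sqrt{\log T}$ and $\eta=e^{-\sqrt T}$. We use a coarse scale, with index $0$, and a fine scale, with index $1$:
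\[
L_0=\sqrt T,\quad L_1=T/m,\qquad r_i=e^{-L_i},\quad q_i=\lceil C_1L_i\rceil,\qquad \delta_0=e^{-T^{3/4}},\quad\delta_1=e^{-T/\sqrt m}.
\]
The constant $C_1\ge1$ is chosen in the proof of Proposition~\ref{private}.

Let $g_*$ be the metric obtained by setting the coordinates of level $\ge q_0$ to zero, and let $h_*$ be its entropy. Set
\[
N=e^{h_*T},\qquad D_*(x)=\frac{e^{h_*x}}{2x},\qquad \cG=\{\gamma:\ \ell_\gamma(g_*)\in[T-4,T+4]\}.
\]
Then $|h-h_*|T=o(1)$, and $\cG$ contains every $\gamma$ with $|\ell_\gamma-T|\le3$. We write $\PP_*$ and $\E_*$ for probability and expectation given the coordinates of level $<q_0$. Under $\PP_*$, any object determined by those coordinates counts as deterministic.

Fix a point $o$ in the universal cover $\tilde M$. Let $\Omega_T$ be the event that $\sharp\cG\ge N/T^2$ and
\begin{equation}\label{orbit}
\sharp\{a\in\pi_1(M):\ d_{g_*}(o,ao)\le R\}\le Te^{h_*R},\qquad0\le R\le2T.
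\end{equation}
For a fixed $g_\omega$, the orbit counting function is $O(e^{hR})$ \cite{Coo93}. Together with \eqref{margulis}, this shows that each $\omega$ lies in $\Omega_T$ for all large $T$. \emph{All estimates on $\cG$, $\PP_*$ and $\E_*$ are made on $\Omega_T$.}

We say that $\gamma$ is \emph{$r$-covered} by a family $S$ if every vector of $\bga$ is within distance $r$ of $\bigcup_{\beta\in S}\bbe$. Unless another metric is named, this refers to $g_*$.

\begin{prop}\label{private}
Let $i\in\{0,1\}$ and $F\subset S\subset\cG$, with $\sharp S\le T^3$. Assume that no $\gamma\in F$ is $r_i^2$-covered by $S\setminus\{\gamma\}$. Fix the coordinates of level $<q_i$. Then each $\gamma\in F$ can be given a \emph{private} coordinate of level $q_i$, with the following property. Once all the non-private coordinates are fixed, the lengths of the members of $S\setminus F$ are constant, while the $\ell_\gamma$, $\gamma\in F$, are independent and have densities $p_\gamma\in C_c^\infty(\R)$ with
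\begin{equation}\label{density}
\|p_\gamma\|_{C^j}\le\exp(C_jL_i\log\log T),\qquad j\ge0.
\end{equation}
\end{prop}

We begin by passing from $T^1M$ to $M$. This is a version of the almost-intersection argument of \cite{Sch20}.

\begin{lem}\label{point}
For each $\gamma\in F$ and each metric $g$ of our family, some point of the $g$-geodesic $\gamma$ is at distance at least $e^{-CL_i}$ from all the $g$-geodesics of $S\setminus\{\gamma\}$.
\end{lem}

\begin{proof}
Write $L=L_i$. Suppose that $\gamma$ is $e^{-AL}$-covered by $S\setminus\{\gamma\}$ for $g$. By \eqref{growth}, every segment of length $AL/\kappa$ on a lift of $\gamma$ stays within distance $1$ of a lift of another member of $S$. By the Morse lemma, the same holds for $g_*$, with length $cAL$ and distance $C$. In negative curvature, the tangent directions are then within $Ce^{-c'AL}$ in the middle of the segment. For a large constant $A$, this contradicts the assumption.

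Thus, for $g$, some vector $\dot\gamma(0)$ is at distance at least $r=e^{-AL}$ from every $\bbe$ with $\beta\in S\setminus\{\gamma\}$. Cut these geodesics into at most $CT^4$ segments of length $\le1$. If $\gamma(t)$ and $\gamma(t')$, with $0\le t<t'\le1$, are both within $u$ of the same segment of $\beta$, then $d(\dot\gamma(0),\bbe)\le Cu/(t'-t)$. So the times $t\in[0,1]$ at which $\gamma$ is within $u$ of a given segment form a set of diameter at most $Cu/r$. For $u=crT^{-4}$, these sets do not cover $[0,1]$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{private}]
Write $q=q_i$. Apply the lemma to the metric whose coordinates of level $\ge q$ vanish, and choose $x\in\mathcal X_q$ within $e^{-q}$ of the point obtained. The remaining coordinates move geodesics by $O(e^{-2q})$. So if $C_1$ is large, then for all their values $\gamma$ meets $B(x,2e^{-q})$, while the other members of $S$ miss the support of $b_{q,x}$.

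The first variation formula reads
\[
\frac{\partial\ell_\beta}{\partial\omega_{q,x}}=\frac12(\log q)^{-q}\int_\beta b_{q,x}\,\bar g(\dot\beta,\dot\beta)\,ds.
\]
It vanishes for $\beta\in S\setminus\{\gamma\}$, and is at least $c(\log q)^{-q}e^{-q}\ge\exp(-CL_i\log\log T)$ for $\beta=\gamma$. We take $\omega_{q,x}$ as the private coordinate of $\gamma$. Each $\ell_\gamma$, $\gamma\in F$, depends on its own private coordinate and on no other private one. The change of variables formula and \eqref{derivatives} give \eqref{density}.
\end{proof}

\section{Overlaps of closed geodesics}

This section contains two probabilistic estimates. The first is crude, but fails only with a very small probability.

\begin{prop}\label{sums}
Fix $j\ge1$. For $\gamma\in\cG$, let $\psi_\gamma:\R\to\mathbb C$ satisfy $|\psi_\gamma|\le1$ and $|\int\psi_\gamma p|\le\xi\|p\|_{C^j}$ for all $p\in C_c^\infty(\R)$. For $T$ large, depending on $j$,
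\[
\PP_*\Big(\Big|\sum_{\gamma\in\cG}\psi_\gamma(\ell_\gamma)\Big|>e^{T^{2/3}}\big(\xi N+\sqrt N\big)\Big)\le e^{-T^{5/2}}.
\]
\end{prop}

The second works at the scale of the mean spacing. Working in the metric $g_*$, call $\gamma\in\cG$ \emph{recurrent} if $d(\dot\gamma(s),\pm\dot\gamma(s'))\le\sqrt{r_1}$ for some sign and some times $s,s'$ at distance at least $1$ modulo the length of $\gamma$. Set $K=\lceil T(\log T)^2\rceil$.

\begin{prop}\label{products}
Let $\Psi:\R\to[-3,3]$ satisfy
\[
\int|\Psi|\le\frac{T^3}N,\qquad\Big|\int\Psi p\Big|\le\frac{T^3\delta_1}N\|p\|_{C^1}\quad\text{for all }p\in C_c^\infty(\R).
\]
Let $E$ be an event determined by the coordinates of level $<q_1$. Then
\[
\sum_S\Big|\E_*\Big[\one_E\prod_{\gamma\in S}\Psi(\ell_\gamma)\Big]\Big|\le\eta,
\]
where $S$ runs over the nonempty subsets of $\cG$ having at most $K+1$ members, of which at most $\sqrt T$ are recurrent.
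\end{prop}

Both rest on the same alternative. Either a geodesic has a private coordinate, which produces cancellation, or it follows other geodesics, and there are fewer ways to choose it. All the geometry in this section is that of $g_*$.

\subsection{Counting geodesics that overlap}

Fix a bounded fundamental set $Q\subset\tilde M$ containing $o$. The \emph{label} of a path in $M$ is the element $a\in\pi_1(M)$ such that the lift starting in $Q$ ends in $aQ$. Labels multiply under concatenation, so a closed geodesic cut into consecutive segments is determined by their labels.

By \eqref{orbit}, a segment of length at most $\tau\le T+4$ has at most $CTe^{h_*\tau}$ possible labels. In particular $\sharp\cG\le T^2N$. If the endpoints of some lift are known up to a bounded distance, there are at most $C$ possible labels. Hence a segment whose length is known up to $O(1)$, and which follows a known geodesic of length $O(T)$ at distance at most $1$, has at most $CT$ possible labels.

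In a tuple $(\gamma_1,\dots,\gamma_k)\in\cG^k$, call the index $i$ \emph{free} if $\gamma_i$ is not $r_0$-covered by the $\gamma_j$ with $j\ne i$.

\begin{lem}\label{tuples}
For $k\le2T^2$, at most $T^{Ck\sqrt T}N^{(k+f)/2}$ tuples in $\cG^k$ have exactly $f$ free indices.
\end{lem}

\begin{proof}
Cut each $\gamma_i$ into $n=\lceil2\kappa\sqrt T\rceil$ equal pieces. They have length at most $L_0/\kappa$. If $i$ is not free, \eqref{growth} shows that each piece of $\gamma_i$ follows some $\gamma_j$, $j\ne i$, at distance at most $1$. Among these $(k-f)n$ pieces, either half or more have $j<i$, or half or more have $j>i$. By symmetry, consider the first case, and choose $\gamma_1,\dots,\gamma_k$ in this order. There are at most $2^{kn}$ ways to say which pieces follow an earlier geodesic. Each of them has at most $CkT$ possible labels. Each of the others, which number at most $(k+f)n/2$, has at most $CTN^{1/n}$.
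\end{proof}

Call two distinct geodesics $\beta,\gamma$ \emph{linked} if $d(\bbe,\bga)\le\sqrt{r_1}$.

\begin{lem}\label{rare}
At most $Ne^{-cL_1}$ members of $\cG$ are recurrent, or linked to a given $\beta\in\cG$.
\end{lem}

\begin{proof}
Let $\tau=L_1/(20\kappa)$. If $\gamma$ is linked to $\beta$, a segment of $\gamma$ of length $\tau$ follows $\beta$ at distance at most $1$. This segment has at most $CT$ possible labels, and its complement at most $CTe^{h_*(T-\tau)}$.

If $\gamma$ is recurrent, we may assume that $d(\dot\gamma(0),\pm\dot\gamma(s))\le\sqrt{r_1}$, where $s$ lies between $1$ and half the length of $\gamma$. Then
\[
d(\dot\gamma(t),\pm\dot\gamma(s\pm t))\le r_1^{1/4},\qquad|t|\le5\tau.
\]
With the minus sign, the value $t=s/2$ is impossible, so $s>10\tau$. With the plus sign and $s<\tau$, we iterate the inequality to replace $s$ by a multiple in $[\tau,2\tau]$; the distance stays below $1$ for $t\in[0,\tau]$. In all cases, $\gamma([0,\tau])$ follows a part of the complementary segment at distance at most $1$. The label of the complement determines its lift up to a bounded distance, by convexity. So the same count applies.
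\end{proof}

\begin{lem}\label{covered}
Let $B\subset\cG$ have at most $n$ members, where $1\le n\le T^2$. At most $T^{CT/L_i}$ members of $\cG$ are $r_i$-covered by $B$. For $i=1$, at most $(Cnm)^{Cm}$ of them are not recurrent.
\end{lem}

\begin{proof}
Let $\tau=L_i/(20\kappa)$. Choose a set $Z$ of at most $CnT/L_i$ vectors meeting every orbit segment of length $\tau$ in $\bigcup_{\beta\in B}\bbe$. If $\gamma$ is $r_i$-covered, then in every time interval of length $\tau$ the vector $\dot\gamma$ comes within $r_ie^{\kappa\tau}$ of $Z$. We can thus cut $\gamma$, at cyclically ordered times $t_j$, into at most $CT/L_i$ pieces of lengths $u_j\le3\tau$, so that for some $z_j\in Z$,
\[
d(\dot\gamma(t_j+u),\Phi^uz_j)\le r_i^{4/5},\qquad0\le u\le3\tau.
\]
Given $z_j$, and $u_j$ up to an error of $1$, the $j$-th piece has at most $C$ possible labels. This proves the first bound.

Now let $i=1$, and assume that $\gamma$ is not recurrent. The number $u_j$ belongs to
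\[
\{u\in[0,3\tau]:\ d(\Phi^uz_j,z_{j+1})\le2r_1^{4/5}\}.
\]
Any $u$ in this set satisfies $d(\dot\gamma(t_j+u),\dot\gamma(t_j+u_j))\le4r_1^{4/5}$, hence $|u-u_j|<1$. So the sequence $(z_j)$ already determines each $u_j$ up to an error of $1$. There are at most $(Cnm)^{Cm}$ such sequences.
\end{proof}

\subsection{Proof of Proposition \ref{sums}}

Let $k=2T^2$, and expand the $k$-th absolute moment as a sum over $\cG^k$. Consider a tuple with $f$ free indices. We integrate their private coordinates, given by Proposition~\ref{private} with $i=0$, and bound the other factors by $1$. The tuple contributes at most $(\xi T^{\sqrt T})^f$. By Lemma~\ref{tuples}, the moment is at most
\[
T^{Ck\sqrt T}\sum_{f=0}^k(\xi N)^fN^{(k-f)/2}\le\Big(T^{C\sqrt T}\big(\xi N+\sqrt N\big)\Big)^k.
\]
Markov's inequality concludes the proof.\qed

\subsection{Proof of Proposition \ref{products}}

We attach to each $S$ three disjoint subsets $F,B,B'$. The set $F$ consists of the members that are not $r_1T^{-2}$-covered by the rest of $S$.

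Starting from $S\setminus F$, remove one at a time, for as long as possible, a member that is $r_0T^{-2}$-covered by the other remaining members. Call $B$ the set that is left. Since there are fewer than $T^2$ removals, every member of $S\setminus F$ is $r_0$-covered by $B$.

Start again from $S\setminus F$, now with the radius $r_1T^{-2}$ and never removing a member of $B$. This leaves a set $B\sqcup B'$, which $r_1$-covers every member of $S\setminus F$. Write $f,b,b'$ for the cardinalities of $F,B,B'$, and $n=f+b+b'\ge1$.

\medskip
\emph{Step 1: the contribution of one set.} We apply Proposition~\ref{private} three times. First integrate the private coordinates of level $q_1$ of $F$, relative to $S$. They do not affect $E$. As $\log\log T=o(\sqrt m)$, each gives a factor at most
\[
T^3\delta_1N^{-1}e^{CL_1\log\log T}\le e^{-L_1}/N.
\]
Then take absolute values, drop $\one_E$, and bound by $3$ the remaining factors outside $B\cup B'$. Next integrate the private coordinates of level $q_1$ of $B'$, relative to $B\cup B'$. Each gives at most $T^3N^{-1}e^{CL_1\log\log T}\le N^{-1/2}$. Finally integrate the private coordinates of level $q_0$ of $B$, relative to $B$. We obtain
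\begin{equation}\label{oneset}
\Big|\E_*\Big[\one_E\prod_{\gamma\in S}\Psi(\ell_\gamma)\Big]\Big|\le3^{\sharp S}\,w,\qquad w=\Big(\frac{e^{-L_1}}N\Big)^fN^{-b'/2}\Big(\frac{T^{\sqrt T}}N\Big)^b.
\end{equation}

\emph{Step 2: few members of $B$ are isolated.} Call $\beta\in B$ isolated if it is neither recurrent nor linked to another member of $B$. We claim that there are at most $Cm(f+b')$ isolated members.

Let $\beta$ be isolated. We first show that $\bbe$ comes within $3r_1$ of the tangent vectors of a member of $F\cup B'$. As $\beta\notin F$, there is $\gamma\in S\setminus\{\beta\}$ with $d(\bbe,\bga)\le r_1$. If $\gamma\in F$, we are done. Otherwise, choose lifts $\tilde\beta,\tilde\gamma$ to $\tilde M$ realizing this distance. They are distinct lines, so they diverge, and some vector $v$ tangent to $\tilde\gamma$ is at distance exactly $2r_1$ from the tangent vectors of $\tilde\beta$.

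Since $B\cup B'$ covers $\gamma$, the vector $v$ is within $r_1$ of a vector tangent to a lift $\tilde\beta'$ of some $\beta'\in B\cup B'$. The lines $\tilde\beta$ and $\tilde\beta'$ are then distinct, and have tangent vectors within $3r_1$ of each other. If $\beta'=\beta$, then $\beta$ is recurrent, because nontrivial deck transformations move points by more than $10$. If $\beta'\in B\setminus\{\beta\}$, the two are linked. Hence $\beta'\in B'$.

Now cut the members of $F\cup B'$ into at most $Cm(f+b')$ pieces of length at most $L_1/(20\kappa)$. By \eqref{growth}, two geodesics that come within $3r_1$ of the same piece in $T^1M$ are linked. Each piece thus accounts for at most one isolated member, and the claim follows.

\medskip
\emph{Step 3: the sum over $(F,B,B')$.} Fix $f,b,b'$. At least $u=\max(0,b-Cm(f+b'))$ members of $B$ are not isolated. List $B$ by exploring in turn the connected components of the graph of links. Then at least $u/2$ members are recurrent or linked to an earlier member. By Lemma~\ref{rare}, there are at most $(2T^2N)^be^{-cL_1u}$ choices for $B$.

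Given $B$, Lemma~\ref{covered} with $i=0$ leaves at most $T^{Cb'\sqrt T}$ choices for $B'$. There are at most $(T^2N)^f$ choices for $F$. Since $n\le Cm(u+f+b')$ and $L_1/m=T/\log T$,
\begin{equation}\label{triples}
\sum_{(F,B,B')}w\le\exp\big(Cb\sqrt T\log T-cL_1(u+f+b')\big)\le\exp\Big(-\frac{c'nT}{\log T}\Big).
\end{equation}

\emph{Step 4: the sum over $S$.} Fix $(F,B,B')$. By Lemma~\ref{covered}, the other members of $S$ lie in a set of cardinality at most $T^{Cm}$. So if all the corresponding sets $S$ have at most $s$ members, the sum of $3^{\sharp S}$ over them is at most $T^{Cms}$.

If $n\ge(\log T)^5$, we take $s=K+1$. If $n<(\log T)^5$, the second part of Lemma~\ref{covered} gives
\[
\sharp S\le n+(Cnm)^{Cm}+\sqrt T\le2\sqrt T,
\]
and we take $s=2\sqrt T$. In both cases $ms\log T=o(nT/\log T)$. By \eqref{oneset} and \eqref{triples}, the total is at most $\sum_{n\ge1}(n+1)^2e^{-cnT/\log T}\le\eta$.\qed

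\section{Lengths in short intervals}

For $I\subset\R$, let $X(I)$ be the number of closed geodesics with length in $I$, and let $|I|$ be the Lebesgue measure of $I$. We first identify the density of lengths at intermediate scales.

\begin{prop}\label{short}
For almost every $\omega$ there is $c>0$ such that $X([x,x+\delta])\sim\delta D(x)$ as $x\to\infty$, uniformly for $e^{-cx}\le\delta\le1/x$.
\end{prop}

For surfaces, this is true for every metric \cite{Dol98,PS98}. We follow the scheme of these papers, with Proposition~\ref{sums} as the source of cancellation.

At the scale of the mean spacing, we then show that $X(I)$ has the generating function of a Poisson variable with parameter
\[
\lambda(I)=\int_I\rho(x)\,dx,\qquad\rho(x)=\frac{X([x-\delta_0,x+\delta_0])}{2\delta_0}.
\]

\begin{prop}\label{poisson}
Let $E$ be an event determined by the coordinates of level $<q_1$, on which $\rho\le2D_*$ throughout $[T-2,T+2]$. Let $I\subset[T-2,T+2]$ be a Borel set with $0<|I|\le T^2(\log T)/N$. Then, uniformly for $z\in[-1,0]$ and with $0^0=1$,
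\begin{equation}\label{generating}
\E_*\big[\one_E(1+z)^{X(I)}e^{-z\lambda(I)}\big]=\PP_*(E)+O(\eta).
\end{equation}
Moreover, $\E_*[\one_EX(I)^k]\le T^{2k}$ for each fixed $k\ge1$ and $T$ large.
\end{prop}

\subsection{Proof of Proposition \ref{short}}

We use Bowen's coding \cite{Bow73,PP90} for one metric of the family, and transport it to the others by structural stability. It provides a mixing one-sided subshift of finite type $(\Sigma,\sigma)$, and assigns to each pair $(n,z)$ with $\sigma^nz=z$ an oriented, possibly iterated, closed geodesic. These data do not depend on $\omega$.

The length of this geodesic is a Birkhoff sum $\tau_n(z)\in[n/C,Cn]$, where $\tau$ is a H\"older function depending on $\omega$ and $-h\tau$ has zero pressure. For given $n$, a geodesic is assigned to at most $Cn$ points. A primitive oriented geodesic comes from exactly one $n$ and one orbit of $n$ points, unless it meets the boundary of a rectangle. These exceptional geodesics lie in a proper closed invariant set. So they have exponential growth rate less than $h$, as do the iterated geodesics.

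For a word $w$, with cylinder $[w]$, put
\[
Z_n^w(t)=\sum_{z\in[w],\ \sigma^nz=z}e^{-(h+it)\tau_n(z)},
\]
and write $Z_n(t)$ when $w$ is empty. We have $Z_n(0)=O(1)$.

\medskip
\emph{Step 1: random cancellation.} There is $c_0>0$ such that, almost surely, for every $\alpha>0$ and all large $n$,
\begin{equation}\label{cancel}
|Z_n^w(t)|\le e^{-c_0n}\qquad\text{if }|w|\le n\text{ and }e^{\alpha n}\le|t|\le e^n.
\end{equation}
It suffices to treat one rational $\alpha$. Iterated geodesics contribute $O(e^{-cn})$. The rest of the sum is $\sum_\gamma c_\gamma e^{-(h+it)\ell_\gamma}$, with deterministic coefficients $0\le c_\gamma\le Cn$. Insert a smooth partition of unity $1=\sum_{T\in\mathbb Z}\chi(\ell-T)$, with $\chi$ supported in $[-1,1]$. Only values $T\asymp n$ occur. For $0\le\operatorname{Re}s\le C$ and $e^{\alpha n}\le|\operatorname{Im}s|\le e^n$, consider
\[
\psi_\gamma(\ell)=\frac{c_\gamma}{C'n}\chi(\ell-T)e^{-s(\ell-T)}.
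\]
Integration by parts shows that Proposition~\ref{sums} applies with $\xi=N^{-1/2}$, for some $j=j(\alpha)$. We apply it to all $w$, all $T$, and all $s$ in a grid of mesh $e^{-Cn}$. These are $e^{O(n)}$ cases. By the Borel--Cantelli lemma, almost surely $|\sum\psi_\gamma(\ell_\gamma)|\le2e^{T^{2/3}}\sqrt N$ in all of them for large $n$. The sums have Lipschitz constant $e^{O(n)}$ in $s$, so a fine enough grid gives the same bound, up to a factor $2$, at $s=h+it$. Each $T$ therefore contributes at most $Cne^{-hT}e^{T^{2/3}}\sqrt N\le e^{-hT/3}$. This proves \eqref{cancel}.

For the rest of the proof, $\omega$ is fixed and constants may depend on it.

\medskip
\emph{Step 2: transfer operators.} Choose $\theta<1$ such that $\tau$ is Lipschitz for the usual metric $d_\theta$ on $\Sigma$. For $|t|\ge2$, set
\[
\cL_tu(x)=\sum_{\sigma y=x}e^{-(h+it)\tau(y)}u(y),\qquad\|u\|_t=\|u\|_\infty+|t|^{-1}\operatorname{Lip}(u).
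\]
The standard bounds \cite{PP90,Dol98} are $\sum_{\sigma^jy=x}e^{-h\tau_j(y)}\le C$ and
\begin{equation}\label{LY}
\|\cL_t^ju\|_t\le C\|u\|_\infty+C\theta^j\|u\|_t.
\end{equation}

Let $k$ be the least integer with $\theta^k\le t^{-2}$, and let $n=Ak$ for a large integer $A$. Fix $x\in\Sigma$ and a word $y$ of length $k$. Let $x'$ consist of the first $k$ letters of $x$, followed by a word of bounded length that makes $x'y$ admissible. Put $n'=n+|x'|$. The words $v$ with $|yv|=n$ and $yvx$ admissible correspond bijectively to the fixed points $z=(x'yv)^\infty$ of $\sigma^{n'}$ in $[x'y]$. Moreover,
\[
\tau_{n'}(z)=a+\tau_n(yvx)+O(\theta^k),
\]
where $a=O(k)$ does not depend on $v$. A function $u$ varies by at most $\|u\|_t/|t|$ on $[y]$. Summing over $v$ and then over $y$, we get
\[
|\cL_t^nu(x)|\le\Big(e^{Ck}\max_y|Z_{n'}^{x'y}(t)|+C|t|^{-1}\Big)\|u\|_t,
\]
with $C$ independent of $A$. Choose $A$ large, and then $\alpha$ small. By \eqref{cancel}, the right side is at most $C\|u\|_t/|t|$ for large $|t|$.

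Now \eqref{LY} gives $\|\cL_t^{2n}\|_t\le C/|t|\le|t|^{-1/2}$, and also $\|\cL_t^j\|_t\le C$ for all $j$. Since $n=O(\log|t|)$, there is $t_0$ such that
\begin{equation}\label{contraction}
\|\cL_t^j\|_t\le C|t|e^{-cj},\qquad j\ge0,\quad|t|\ge t_0.
\end{equation}

Next let $n$ be arbitrary, let $k=\lceil\alpha n\rceil$, and pick $x_w\in[w]$ for each word $w$ of length $k$. Comparing the periodic point $v^\infty\in[w]$, $|v|=n$, with the point $vx_w$ gives
\[
Z_n(t)=\sum_{|w|=k}(\cL_t^n\one_{[w]})(x_w)+O(|t|\theta^k).
\]
Here $\sum_w\|\one_{[w]}\|_t\le e^{Ck}$. For small $\alpha$, \eqref{contraction} yields
\begin{equation}\label{traces}
|Z_n(t)|\le C|t|e^{-cn},\qquad|t|\ge t_0.
\end{equation}

\emph{Step 3: counting.} Define a positive measure $\nu_x$ on $\R$ by
\[
\nu_x(\psi)=\sum_{x/C\le n\le Cx}\frac xn\sum_{\sigma^nz=z}e^{-h\tau_n(z)}\psi(\tau_n(z)-x).
\]
Its total mass is $O(x)$. On $[-x/2,x/2]$, it differs by $O(e^{-cx})$ in total variation from $\psi\mapsto2x\sum_\gamma e^{-h\ell_\gamma}\psi(\ell_\gamma-x)$. By \eqref{margulis}, $\nu_x$ tends vaguely to Lebesgue measure, and $\nu_x([u,u+1])\le C(1+|u|)$.

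Choose a Schwartz function $\phi$ with $\hat\phi=1$ on $[-t_0,t_0]$. For $\psi\in C_c^\infty(\R)$, let $\psi_\delta=\delta^{-1}\psi(\cdot/\delta)$. As $\delta\to0$, we have $\psi_\delta*\phi\to(\int\psi)\phi$ in Schwartz space. Hence $\nu_x(\psi_\delta*\phi)\to\int\psi$ when $x\to\infty$ and $\delta\to0$. On the other hand, Fourier inversion and \eqref{traces} give
\[
|\nu_x(\psi_\delta-\psi_\delta*\phi)|\le Ce^{-cx}\int|t||\hat\psi(\delta t)|\,dt\le C_\psi\delta^{-2}e^{-cx}.
\]
Thus $\nu_x(\psi_\delta)\to\int\psi$ uniformly for $e^{-cx/3}\le\delta\le1/x$. It remains to approximate $\one_{[0,1]}$ from above and below.\qed

\subsection{Proof of Proposition \ref{poisson}}

We expand a product over $\cG$ and truncate it at order $K$, as in Brun's pure sieve. Split $\cG=\cG'\sqcup\cG''$, where $\cG''$ is the set of recurrent geodesics, and split $X=X(I)=X'+X''$ accordingly. Write $\lambda=\lambda(I)$ and $\Lambda=T(\log T)^{3/2}$. Then $\Lambda=o(K)$, and $\lambda=o(\Lambda)$ on $E$.

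\medskip
\emph{Step 1: centering.} Let $v_i=\one_I*(2\delta_i)^{-1}\one_{[-\delta_i,\delta_i]}$. Then $\lambda=\sum_\gamma v_0(\ell_\gamma)$ and $0\le v_i\le|I|/\delta_i\le N^{-1/2}$. By Lemma~\ref{rare}, $\cG''$ contributes $o(\eta)$ to $\lambda$.

The function $\delta_1|I|^{-1}(v_1-v_0)$ satisfies the assumptions of Proposition~\ref{sums} with $j=1$ and $\xi=2\delta_0\delta_1$. So, outside an event of probability $2e^{-T^{5/2}}$, the sums of $(v_1-v_0)(\ell_\gamma)$ over $\cG'$ and over $\cG''$ are bounded in absolute value by
\[
|I|\,e^{T^{2/3}}\big(2\delta_0N+\sqrt N/\delta_1\big)=o(\eta).
\]
Hence there is $E_0\subset E$, with $\PP_*(E\setminus E_0)\le2e^{-T^{5/2}}$, on which
\begin{equation}\label{centering}
\Big|\sum_{\gamma\in\cG'}v_1(\ell_\gamma)-\lambda\Big|+\sum_{\gamma\in\cG''}v_1(\ell_\gamma)\le\eta.
\end{equation}
The random variables in the proposition are at most $e^\Lambda$ and $(T^2N)^k$, so we may replace $E$ by $E_0$. We write $\langle\,\cdot\,\rangle=\E_*[\one_{E_0}\,\cdot\,]$.

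Let $\Psi=1$ on $I$ and $\Psi=-v_1$ elsewhere. Then $\int|\Psi|\le2|I|$ and $|\int\Psi p|\le|I|(\delta_1+N^{-1/2})\|p\|_{C^1}$, so Proposition~\ref{products} applies to $3\Psi$. Define
\[
P(z)=\prod_{\gamma\in\cG'}\big(1+z\Psi(\ell_\gamma)\big)=\sum_jP_jz^j,\qquad Y=\sum_{\gamma\in\cG''}\Psi(\ell_\gamma).
\]
For $j\le K$, both $3^j|P_j|$ and $|YP_j|$ are at most $(3T^2N)^{K+1}=e^{o(T^{5/2})}$. So $E\setminus E_0$ is negligible here too, and
\begin{equation}\label{coefficients}
\sum_{j=1}^K3^j|\langle P_j\rangle|+\sum_{j=0}^K|\langle YP_j\rangle|=O(\eta).
\end{equation}

\emph{Step 2: moments.} On $E_0$, let $\mu$ be the sum of $v_1(\ell_\gamma)$ over the $\gamma\in\cG'$ with $\ell_\gamma\notin I$. Taking the product over the same $\gamma$, we have
\begin{equation}\label{factor}
P(z)=(1+z)^{X'}e^{-\mu z}W(z),\qquad W(z)=\prod\big(1-zv_1(\ell_\gamma)\big)e^{zv_1(\ell_\gamma)}.
\end{equation}
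As $\sum v_1(\ell_\gamma)^2\le\Lambda N^{-1/2}$, we have $|W-1|\le N^{-1/3}$ on the disc $|z|\le2K$. The Taylor coefficients of $W$ thus satisfy $W_0=1$ and $|W_i|\le(2K)^{-i}$.

Consider $H(z)=e^{(\Lambda-\mu)z}W(z)$. Since $\Lambda-\mu\ge1$, its coefficient of order $j\le K$ is at least
\[
\frac{(\Lambda-\mu)^j}{j!}\Big(1-\sum_{i\ge1}|W_i|K^i\Big)\ge0,
\]
and $H(0)=1$. Comparing coefficients in $(1+z)^{X'}H(z)=P(z)e^{\Lambda z}$ and using \eqref{coefficients}, we find for $j\le K$ that
\begin{equation}\label{binomial}
\Big\langle\binom{X'}j\Big\rangle\le\sum_{i=0}^j\langle P_i\rangle\frac{\Lambda^{j-i}}{(j-i)!}\le\sum_{i=0}^j3^{-i}\frac{\Lambda^{j-i}}{(j-i)!}\le3^{-j}e^{3\Lambda}.
\end{equation}
For $j\le\sqrt T$, Proposition~\ref{products} allows the same argument with $\cG$ in place of $\cG'$. The second sum in \eqref{binomial} then gives $\langle\binom Xj\rangle\le(1+\Lambda)^j$. This proves the moment bound of the proposition.

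\medskip
\emph{Step 3: truncation.} Let $z\in[-1,0]$. Order $\cG'$, and group the terms of degree $\ge K$ in $P(z)$ according to their first $K$ factors. Every partial product of the $1+z\Psi(\ell_\gamma)$ lies in $[0,e^\Lambda]$, so
\[
\Big|P(z)-\sum_{j<K}P_jz^j\Big|\le e^\Lambda\sum_{j=0}^K\binom{X'}j\frac{\Lambda^{K-j}}{(K-j)!}.
\]
By \eqref{binomial}, the mean of the right side is at most $e^{7\Lambda}3^{-K}\le2^{-K}$. This remains $O(\eta)$ after multiplication by $|Y|\le T^2N$. Hence \eqref{coefficients} gives
\[
\langle P(z)\rangle=\PP_*(E)+O(\eta),\qquad\langle YP(z)\rangle=O(\eta).
\]
We have $P(z)\ge0$, and $X''\le Y+\eta$ by \eqref{centering}. So $\langle X''P(z)\rangle=O(\eta)$. Since $0\le1-(1+z)^{X''}\le X''$,
\[
\langle(1+z)^{X''}P(z)\rangle=\PP_*(E)+O(\eta).
\]

Finally, if $X'\le N^{1/4}$, then $|\mu-\lambda|\le\eta+X'N^{-1/2}\le2\eta$, and \eqref{factor} gives
\[
(1+z)^Xe^{-z\lambda}=(1+O(\eta))\,(1+z)^{X''}P(z).
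\]
By \eqref{binomial}, the part of $E_0$ where $X'>N^{1/4}$ has probability at most $(KN^{-1/4})^K$. There, both $(1+z)^Xe^{-z\lambda}$ and $(1+z)^{X''}P(z)$ lie in $[0,e^\Lambda]$. This proves \eqref{generating}.\qed

\section{Proof of Theorem \ref{main}}

Fix a rational $\eps\in(0,1/3)$. Let $E_T$ be the subset of $\Omega_T$ defined by the following condition on the metric whose coordinates of level $\ge q_1$ are set to zero: for each closed interval $I\subset[T-3,T+3]$ with $\delta_0\le|I|\le3\delta_0$, the ratio $X(I)/\int_ID_*$ is within $\eps/2$ of $1$.

The omitted coordinates move the relevant lengths by $o(\delta_0)$. By Proposition~\ref{short}, almost every $\omega$ therefore lies in $E_T$ for all large $T$. For the same reason, on $E_T$,
\begin{equation}\label{rho}
(1-\eps)D_*\le\rho\le(1+\eps)D_*\quad\text{throughout }[T-2,T+2].
\end{equation}
So Proposition~\ref{poisson} applies to $E_T$.

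We unfold the spectrum with the map $u(x)=\int_T^xD_*$ on $[T-2,T+2]$. For a finite union of intervals $J\subset[-T^2,T^2]$ with $0<|J|\le CT$, and for $0\le y\le u(T+1)+1$, set
\[
I_y=u^{-1}(y+J),\qquad R_y(z)=(1+z)^{X(I_y)}e^{-z\lambda(I_y)}.
\]
Note that $|I_y|\le CT^2/N$. Divide $[0,u(T+1))$ into $T$ equal intervals $U$, of length $|U|\asymp N/T^2$. A bar will denote the average over $y\in U$.

Suppose that $|J|\le(1-\eps)h_*T$ and $z\in[-1,0]$. If $|y-y'|>2T^2$, then $I_y$ and $I_{y'}$ are disjoint. Applying \eqref{generating} to their union gives $\E_*[\one_{E_T}R_yR_{y'}]=\PP_*(E_T)+O(\eta)$. The other pairs $(y,y')$ form a proportion $O(T^4/N)$ of $U^2$. For them, \eqref{rho} gives $R_{y'}\le e^{(1+\eps)|J|}\le N^{1-\eps^2}$, while $\E_*[\one_{E_T}R_y]\le2$. Therefore $\E_*[\one_{E_T}(\bar R(z)-1)^2]=O(\eta)$. By the Borel--Cantelli lemma, almost surely,
\begin{equation}\label{average}
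|\bar R(z)-1|\le\eta^{1/4}\quad\text{for all large }T\text{ and all }U.
\end{equation}
Here $J$ and $z$ may depend on $T$ and $g_*$ in any prescribed way.

\subsection{Largest gaps}

Take $J=[0,(1+3\eps)h_*T]$. On $E_T$ we have $\lambda(I_y)\ge(1+\eps)h_*T$. So \eqref{generating} with $z=-1$ gives
\[
\PP_*\big(E_T\cap\{X(I_y)=0\}\big)\le2N^{-1-\eps}.
\]
Sum over the $O(N)$ integer values of $y$. Almost surely, for large $T$, each of these intervals contains a length. Hence $s_j\le(1+3\eps+o(1))hT$ whenever $\ell_j\in[T,T+1]$.

Now take $J=[0,(1-\eps)h_*T]$ and $z=-1$ in \eqref{average}. Since $\bar R(-1)>0$, some $I_y$ contains no length. So for every large $T$ there is $j$ with $\ell_j\le T+2$ and $s_j\ge(1-\eps-o(1))hT$. As $\log n\sim h\ell_n$ and $\eps$ is arbitrary, (ii) follows.

\subsection{Correlations}

Fix $k\ge1$ and a finite union $J$ of bounded intervals with rational endpoints. By the moment bound in Proposition~\ref{poisson}, Markov's inequality and the Borel--Cantelli lemma, the average of $(1+X(I_y))^{k+1}$ over each $U$ is almost surely $O(T^{2k+5})$. Since $\lambda(I_y)$ is bounded, the same bound holds for the derivative $\bar R^{(k+1)}$ on $[-1,0]$.

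Let $\tau=T^{-2k-6}$, and apply \eqref{average} at $z=0,-\tau,\dots,-k\tau$. Taking a finite difference of order $k$, we obtain
\[
\bar R^{(k)}(0)=O\big(\tau^{-k}\eta^{1/4}+\tau T^{2k+5}\big)\longrightarrow0.
\]
Writing $(X)_i=X(X-1)\cdots(X-i+1)$, we have
\[
R_y^{(k)}(0)=\sum_{i=0}^k\binom ki(X(I_y))_i\,(-\lambda(I_y))^{k-i}.
\]
By Proposition~\ref{short}, $\lambda(I_y)\to|J|$ uniformly in $y$. Induction on $k$ shows that, almost surely, for all $k$ and all such $J$,
\begin{equation}\label{factorial}
\frac1{|U|}\int_U(X(I_y))_k\,dy\longrightarrow|J|^k,\quad\text{uniformly in }U.
\end{equation}

Write $u_j=u(\ell_j)$. The left side of \eqref{factorial} is $\mu_k(J^k)$, where $\mu_k$ is the average over $y\in U$ of the counting measure of the points $(u_{j_1}-y,\dots,u_{j_k}-y)$ with distinct indices. This measure is symmetric. By inclusion--exclusion, $\mu_k(J_1\times\dots\times J_k)\to\prod|J_i|$ for pairwise disjoint rational intervals $J_i$. Such products fill $J^k$ up to a set of arbitrarily small volume. Together with \eqref{factorial}, this shows that $\mu_k$ tends vaguely to Lebesgue measure.

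Test $\mu_{k+1}$ against $\chi(t_0)\phi(t_1-t_0,\dots,t_k-t_0)$, where $\chi\in C_c(\R)$ has integral $1$. The weight $\int_U\chi(u_j-y)\,dy$ equals $\one_U(u_j)$, except when $u_j$ is within a bounded distance of an endpoint of $U$. By \eqref{factorial}, the number of points within any fixed distance of an endpoint is $O(|U|^{1/i})$ for every $i$, so these terms are negligible. Thus
\[
\frac1{|U|}\sum_{u_j\in U}\ \sum_{j_1,\dots,j_k}\phi(u_{j_1}-u_j,\dots,u_{j_k}-u_j)\longrightarrow\int\phi,
\]
and likewise $\sharp\{j:u_j\in U\}\sim|U|$.

Bounded differences satisfy $u_{j'}-u_j=D(\ell_j)(\ell_{j'}-\ell_j)+o(1)$. Each $U$ contains a proportion $O(1/T)$ of the lengths up to $T+1$. Summing over $U$ and $T$ therefore gives the first assertion of (i). The second follows by the standard inclusion--exclusion argument, which shows that Poisson correlations of all orders imply independent exponential consecutive gaps; see \cite[Appendix A]{KR99}.

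\subsection{Smallest gaps}

Let $\gamma\ne\gamma'$. Near any $\omega$, some bump $b_{q,x}$ has positive integral along $\gamma$ and misses $\gamma'$. So $\ell_\gamma-\ell_{\gamma'}$ has a nonzero partial derivative there, and by Fubini's theorem the lengths are almost surely distinct.

Let $\mathcal P$ be the set of pairs $(\gamma,\gamma')\in\cG^2$ such that $\gamma$ is not $r_0$-covered by $\{\gamma'\}$. By Lemma~\ref{covered}, at most $NT^{C\sqrt T}$ pairs are not in $\mathcal P$. Set
\[
\Delta=\frac1{\delta_0N^2},\qquad\psi=\one_{[-\Delta,\Delta]}-\frac\Delta{\delta_0}\one_{[-\delta_0,\delta_0]},\qquad V=\sum_{(\gamma,\gamma')\in\mathcal P}\psi(\ell_\gamma-\ell_{\gamma'}).
\]
For each pair in $\mathcal P$, Proposition~\ref{private} gives $\E_*|\psi(\ell_\gamma-\ell_{\gamma'})|\le\Delta T^{\sqrt T}$.

Expand $\E_*V^2$ as a sum over quadruples. If a quadruple has a free index, we first integrate the corresponding private coordinate. As $\int\psi=0$, the quadruple contributes at most $\Delta^2\delta_0T^{2\sqrt T}$. By Lemma~\ref{tuples}, at most $N^2T^{C\sqrt T}$ quadruples have no free index, and each contributes at most $\Delta T^{\sqrt T}$. Hence
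\[
\E_*V^2\le T^{C\sqrt T}\big(N^4\Delta^2\delta_0+N^2\Delta\big)=2T^{C\sqrt T}/\delta_0.
\]

By the Cauchy--Schwarz inequality, at least $c\delta_0(\sharp\cG)^2\ge c\delta_0N^2T^{-4}$ pairs in $\cG^2$ have lengths within $\delta_0$ of each other, and most of them lie in $\mathcal P$. If no pair in $\mathcal P$ has lengths within $\Delta$, then $-V\ge cT^{-4}/\delta_0$. This event has probability at most $T^{C\sqrt T}\delta_0$, which is summable in $T$.

So almost surely, for every large $T$, two lengths in $[T-5,T+5]$ differ by at most $\Delta=e^{-2hT+o(T)}$. This proves (iii) and completes the proof of Theorem~\ref{main}.\qed

\end{document}
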